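# Tangent cones of integral varifolds in codimension one, and rectifiability of the free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a stationary integral $m$-varifold has a unique tangent cone, with a power rate of convergence, outside a set of Hausdorff dimension at most $m-2$. The cone is a plane or a finite union of half-planes. No assumption is made on multiplicity, codimension or stability, and mean curvature in $L^2$ is allowed. We then prove that the whole boundary measure of an integral varifold with free boundary and mean curvature in $L^2$ is $(m-1)$-rectifiable.

## 1. Introduction

Throughout, $2\le m<n$ and $V$ is an integral $m$-varifold in an open set $U\subset\mathbb R^n$, with weight $\mu$ and locally bounded first variation. We write $V_{y,r}$ for its image under $x\mapsto (x-y)/r$, and $\mu_{y,r}$ for the weight of $V_{y,r}$.

A *book* is a finite sum of half-planes $\sum_i|L+\mathbb R_+v_i|$. Here $L$ is an $(m-1)$-dimensional subspace, and the unit vectors $v_i\in L^\perp$ may repeat. Nonnegative integer multiples of an $m$-plane are books.

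### Previous results

Let $\Omega$ be a compact domain with $C^2$ boundary and outer normal $N$. A varifold supported in $\Omega$ has *free boundary*, with mean curvature $H_0$, if $\delta V(X)=-\int X\cdot H_0\,d\mu$ for all $X$ tangent to $\partial\Omega$. On $\partial\Omega$, $H_0$ is taken tangent to $\partial\Omega$. Extending work of Grüter–Jost and Edelen, De Masi [DM] proved that then

$$\delta V(X)=-\int X\cdot(H_0+\tilde H)\,d\mu+\int X\cdot N\,d\sigma\qquad\text{for all }X\in C^1. \tag{1.1}$$

Here $\sigma$ is a positive Radon measure on $\partial\Omega$, and $\tilde H=-\mathbf 1_{\partial\Omega}\,N\operatorname{div}_VN$.

De Masi asked whether $\sigma$ is $(m-1)$-rectifiable. He proved this for the part of $\sigma$ with positive lower and finite upper $(m-1)$-density. The later results for capillary varifolds [DEGL, WZ] also rely on a lower density bound. A Cantor-type part of $\sigma$ remained possible.

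Behind this question lies a basic interior problem. Tangent cones of stationary integral varifolds are unique $\mathcal H^m$-almost everywhere, and much finer information is available there [Me, BDF]. At $\mathcal H^{m-1}$-almost every point, the best general result I know is due to Naber and Valtorta [NV]. They show that the set of points with no planar tangent cone is $(m-1)$-rectifiable, and that the *axis* of the tangent cones is unique at $\mathcal H^{m-1}$-almost all of these points. This does not give uniqueness of the cone, and it does not address points with a planar tangent cone of higher multiplicity.

Uniqueness is known under additional hypotheses:

- multiplicity one, for suitable cones [A1, S1, S2];
- stability in codimension one, with a structural condition [MW];
- density two, with a topological condition [BMW];
- area minimality, where it holds $\mathcal H^{m-2}$-almost everywhere [KW, DMS].

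### New results

**Theorem A.** *Suppose $\delta V=-H\mu$ with $H\in L^2_{\rm loc}(\mu)$. There is a set $Z$ with $\dim_{\mathcal H}Z\le m-2$ such that:*

1. *For every $y\in U\setminus Z$, the varifolds $V_{y,r}$ converge as $r\to0$ to a book $\mathbf C_y$.*
2. *For each such $y$ there are $\alpha,C>0$ such that, for small $r$ and all $f\in C^1_c(B_1)$,*
$$\Big|\int f\,d\mu_{y,r}-\int f\,d\|\mathbf C_y\|\Big|\le Cr^\alpha\|f\|_{C^1}.$$
3. *The points $y\in U\setminus Z$ at which $\mathbf C_y$ is not a multiple of a plane are covered by countably many $(m-1)$-dimensional submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$.*

Theorem A applies to every stationary integral varifold in Euclidean space and, by isometric embedding, in any smooth Riemannian manifold. In this generality one cannot expect a regularity theorem near planes of higher multiplicity; see [Br, §6.1] and [DHLS].

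For $H\in L^2$, the bound $m-2$ is sharp even for uniqueness alone. The graph of $x_1\sin\log\log(1/|x|)$ near $0\in\mathbb R^2$ has $H\in L^2$ and infinitely many tangent planes at the origin. Its product with $\mathbb R^{m-2}$ gives the example.

**Theorem B.** *Let $V$ be an integral $m$-varifold with free boundary in $\Omega$, with $H_0\in L^2(\mu)$. Then*

$$\sigma=\vartheta\,\mathcal H^{m-1}\llcorner\Gamma,\qquad 0<\vartheta<\infty,$$

*where $\Gamma$ is covered by countably many $(m-1)$-dimensional submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$. At $\sigma$-almost every $y$, the tangent cone is unique and is a book with $\sum_i v_i=-\vartheta(y)N(y)$.*

This answers De Masi's question for integral varifolds with $L^2$ mean curvature, in every codimension. His partial result also allows real multiplicities $\ge1$ and $H_0\in L^p$ with $1<p<2$. We make no claim in those cases.

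### Method

The main new tool is Proposition 3.1. It bounds the distance of the density ratio from $\frac12\mathbb Z$ *linearly* by the density drops at $m$ affinely independent points. Its proof uses the singular integral argument behind Allard's strong constancy lemma [A2, DDG]. A counting argument in the style of Cheeger–Naber [CN] then gives Theorem A.

For Theorem B, we must also show that $\sigma$ does not charge points with a planar tangent cone. Near such points $\sigma$ resembles a harmonic measure in $\mathbb R^m$, and harmonic measure can have dimension greater than $m-1$ [Wo]. Sections 6–8 show that this part of $\sigma$ would have dimension exactly $m$. Section 9 excludes that, in analogy with Bourgain's theorem [Bo].

Besides (1.1) and textbook analysis, we use three results on integral varifolds with locally bounded first variation. Below, $P$ is the orthogonal projection onto the tangent plane.

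- **Compactness** [A1]. A sequence with locally uniformly bounded mass and first variation subconverges to an integral varifold.
- **Sobolev inequality** [A1, §7; MS]. For $0\le f\in C_c^1$,
$$\|f\|_{L^{m/(m-1)}(\mu)}\le C\int|P\nabla f|\,d\mu+C\int f\,d\|\delta V\|.$$
- **Second order rectifiability** [Me]. Countably many $m$-dimensional $C^2$ submanifolds cover $\mu$-almost all of $U$. At $\mu$-almost every point of each, its mean curvature equals $-d(\delta V)/d\mu$.

## 2. Monotonicity

Write $v^\perp=v-Pv$ and $\delta V=\nu\|\delta V\|$. Fix a smooth $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi'<0$ on $[0,1)$, $\varphi=0$ on $[1,\infty)$ and $\int_{\mathbb R^m}\varphi(|x|^2)\,dx=1$. Inside integrals, $\varphi$ means $\varphi(|x|^2)$. Set

$$M(y,r)=\mu_{y,r}(B_1),\qquad \Theta(y,r)=\int\varphi\,d\mu_{y,r},$$

$$W(y,r)=\int_{B_1}|x^\perp|^2d\mu_{y,r},\qquad R(y,r)=\int_{B_1}|x\cdot\nu|\,d\|\delta V_{y,r}\|,\qquad D=W+R.$$

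For $f\in C_c^1$,

$$r\partial_r\int f\,d\mu_{y,r}=-\int(mf+x\cdot\nabla f)\,d\mu_{y,r}=-\int x^\perp\cdot\nabla f\,d\mu_{y,r}-\delta V_{y,r}(fx).\tag{2.1}$$

In particular,

$$r\partial_r\Theta(y,r)\ge cW(y,r/2)-\varphi(0)R(y,r).\tag{2.2}$$

Call $y$ *admissible* if, as $r\to0$, we have $\|\delta V_{y,r}\|(B_1)=O(1)$ and $R(y,r)=O(r^\beta)$ for some $\beta>0$. At such a point put

$$I(y,r)=(\varphi(0)+1)\int_0^rR(y,s)\frac{ds}s.$$

By (2.2), $\Theta(y,r)+I(y,r)$ is nondecreasing. Let $\Theta(y)$ be its limit at $r=0$, and set

$$\mathbf e(y,r)=\Theta(y,r)+I(y,r)-\Theta(y)\ge0.$$

Integrating (2.2) over $[2r,4r]$ gives

$$D(y,r)\le C\,[\mathbf e(y,4r)-\mathbf e(y,2r)].\tag{2.3}$$

## 3. A linear quantization inequality

**Proposition 3.1.** *Suppose $B_2\subset U$. Let $e_1,\dots,e_{m-1}$ be orthonormal, and set*

$$\mathcal E=\sum_{v\in\{e_1,\dots,e_{m-1},\,x\}}\Big(\int_{B_2}|v^\perp|^2d\mu+\int_{B_2}|v\cdot\nu|\,d\|\delta V\|\Big).$$

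*Then $\operatorname{dist}(2\Theta(0,1),\mathbb Z)\le C\mathcal E$, where $C$ depends only on $m,n,\varphi$.*

*Proof.* Let $L$ be the span of the $e_i$, and write $x=a+b$ with $a\in L$ and $b\in L^\perp$. Put $\tau^2=|b^\perp|^2+\sum_i|e_i^\perp|^2$. Then $\int_{B_2}\tau^2d\mu\le C\mathcal E$. Define $\Pi(x)=(a,|b|)\in\mathbb R^m$ and $\bar\mu=\Pi_\#(\mu\llcorner B_2)$. Note that $|\Pi(x)|=|x|$.

*Step 1: $\bar\mu$ is weakly almost constant.* Use coordinates $(a,t)$ on $\mathbb R^m$. Call $Y\in C_c^\infty(B_2^m;\mathbb R^m)$ *symmetric* if $Y=(\psi_1,\dots,\psi_{m-1},t\psi_m)$ with all $\psi_i$ smooth and even in $t$. Lift it to

$$X=\sum_{i<m}(\psi_i\circ\Pi)\,e_i+(\psi_m\circ\Pi)\,b.$$

Then $|\delta V(X)|\le C_Y\mathcal E$. We have

$$\nabla(\psi_i\circ\Pi)=\sum_{j<m}\partial_j\psi_i\,e_j+t^{-1}\partial_t\psi_i\,b,\qquad \operatorname{div}_Vb=1+\sum_i|e_i^\perp|^2.$$

Since $Pv\cdot v'=v\cdot v'-v^\perp\cdot v'^\perp$, it follows that $|\operatorname{div}_VX-(\operatorname{div}Y)\circ\Pi|\le C_Y\tau^2$. Hence

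$$\Big|\int\operatorname{div}Y\,d\bar\mu\Big|\le C_Y\mathcal E.\tag{3.1}$$

Let $p_0=(0,1)$ and $B=B^m_{1/2}(p_0)$. A field supported in $B$ has a symmetric extension, for which $C_Y\le C\|DY\|_\infty$. By the Hahn–Banach theorem, $\nabla\bar\mu=\operatorname{div}T$ in $B$ for a matrix-valued measure $T$ on $B$ of total mass at most $C\mathcal E$.

*Step 2: the constant is $2\Theta(0,1)$.* Fix a radial $f\in C_c^\infty(B^m_{1/8})$ with $\int f=1$. By Step 1, $|\nabla(f*\bar\mu)|\le C\mathcal E$ on $B_{1/4}(p_0)$.

The function $2\varphi-f(\cdot-p_0)-f(\cdot+p_0)$ is even in $t$ and has integral zero. It is therefore the divergence of a fixed symmetric field. By (3.1),

$$|f*\bar\mu-2\Theta(0,1)|\le C\mathcal E\quad\text{on }B_{1/4}(p_0).$$

*Step 3: a pointwise estimate.* Let the subscript $\delta$ denote mollification at scale $\delta<1/8$. Let $G$ be the fundamental solution of $\Delta$, and set $S_\delta=\sum_{i,j}\partial_i\partial_j(G*T_{ij,\delta})$.

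The function $\bar\mu_\delta-S_\delta$ is harmonic in $B_{1/4}(p_0)$. On $B'=B_{1/8}(p_0)$ it therefore equals its convolution with $f$. Since $|f*S_\delta|\le C\mathcal E$, Step 2 gives

$$|\bar\mu_\delta-S_\delta-2\Theta(0,1)|\le C\mathcal E\quad\text{on }B'.$$

The Calderón–Zygmund weak $(1,1)$ inequality gives $|\{|S_\delta|>s\}|\le C\mathcal E/s$. As $\delta\to0$, $\bar\mu_\delta$ converges almost everywhere to the Lebesgue density $\bar\mu_{ac}$ of $\bar\mu$. Hence, for a larger $C$,

$$|\bar\mu_{ac}-2\Theta(0,1)|\le C\mathcal E\quad\text{on at least three quarters of }B'.$$

*Step 4: integrality.* Let $J$ be the tangential Jacobian of $\Pi$ on $\Pi^{-1}(B)$. With $e_m=b/|b|$, we have $J^2=\det(\delta_{ij}-e_i^\perp\cdot e_j^\perp)_{i,j\le m}$. Thus $0\le1-J\le C\tau^2$.

By the area formula, $\Pi_\#(J\mu)=k(p)\,dp$ on $B$, where $k$ is integer valued. So $k\le\bar\mu_{ac}$ and $\int_B(\bar\mu_{ac}-k)\le C\mathcal E$. By Chebyshev's inequality and Step 3, some $p\in B'$ satisfies $|k(p)-2\Theta(0,1)|\le C\mathcal E$. ∎

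Call $y_0,\dots,y_{m-1}$ a *$(\rho,r)$-spanning family* if $|y_i-y_0|\le2r$ and each $y_i$, $i\ge1$, has distance at least $\rho r$ from the affine hull of its predecessors.

For such a family, take an orthonormal basis of $\operatorname{span}\{y_i-y_0\}$. Each basis vector is a linear combination of the fields $(x-y_i)/r$, with coefficients bounded by $C_\rho$. Proposition 3.1 therefore gives

$$\operatorname{dist}(2\Theta(y_0,r),\mathbb Z)\le C_\rho\sum_{i=0}^{m-1}D(y_i,4r).\tag{3.2}$$

## 4. Decay of the density and proof of Theorem A

A set of diameter at most $2r$ can be split into $C_0\rho^{-n}$ sets of diameter at most $2\rho r$, where $C_0=C_0(n)$. If it contains no $(\rho,r)$-spanning family, it lies within $\rho r$ of an affine $(m-2)$-plane. In that case $C_0\rho^{2-m}$ sets suffice.

**Lemma 4.1.** *For $\beta,\delta\in(0,1]$ there are $\alpha,C>0$ with the following property. Let $0<\eta\le1/4$. Let $S$ be a set of admissible points, of diameter at most $2r$, such that each $y\in S$ satisfies*

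$$B_r(y)\subset U,\qquad 2\Theta(y)\in\mathbb Z,\qquad \mathbf e(y,r)\le\eta,\qquad I(y,tr)\le\eta t^\beta\quad(0<t\le1).$$

*Then for each $t\in(0,1]$, the set $\{y\in S:\mathbf e(y,tr)>C\eta t^\alpha\}$ is covered by $Ct^{2-m-\delta}$ balls of radius $tr$.*

*Proof.* Take $r=1$. Choose $\rho\le1/16$ with $4C_0\le\rho^{-\delta/2}$. Put $u(y,s)=\mathbf e(y,s)+\eta s^\beta$.

For $s\le1$ we have $|\Theta(y,s)-\Theta(y)|\le1/4$, so $2\Theta(y)$ is a nearest integer to $2\Theta(y,s)$. By (3.2) and (2.3), every $(\rho,s)$-spanning family in $S$ with $s\le1/16$ satisfies

$$u(y_0,s)\le C_1\sum_i\,[u(y_i,16s)-u(y_i,s)].\tag{4.1}$$

Choose $\lambda>1$ with $mC_1(\lambda-1)<1$. Define integers $n_k(y)\ge0$, nondecreasing in $k$, by

$$2\eta\lambda^{-n_k(y)-1}<u(y,\rho^k)\le2\eta\lambda^{-n_k(y)}.$$

By (4.1), for $k\ge1$ and any $l$, the set $\{n_{k-1}=n_k=l\}$ contains no $(\rho,\rho^k)$-spanning family.

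Put $\epsilon=\delta/(2n)$, fix $j$, and consider the points with $n_j(y)\le\epsilon j$. They give rise to at most $4^j$ sequences $(n_0,\dots,n_j)$, each with at most $\epsilon j$ jumps.

Split the set of points with a given sequence successively at the scales $1,\rho,\dots,\rho^{j-1}$. All but $\epsilon j+1$ of these steps need only $C_0\rho^{2-m}$ pieces. In total we obtain at most

$$(4C_0)^j\rho^{(2-m)j}\rho^{-n(\epsilon j+1)}\le C\rho^{(2-m-\delta)j}$$

sets of diameter at most $2\rho^j$. Every other point has $\mathbf e(y,\rho^j)\le2\eta\lambda^{-\epsilon j}$. Define $\alpha$ by $\rho^\alpha=\lambda^{-\epsilon}$. The monotonicity of $\mathbf e$ handles intermediate scales. ∎

**Theorem 4.2.** *The conclusions of Theorem A hold for any integral varifold with locally bounded first variation, if $U\setminus Z$ is replaced by $\{\text{admissible points}\}\setminus Z$.*

*Proof.* Call an admissible point $y$ *split* if, for some $\rho>0$ and some $r_j\to0$, there are $(\rho,r_j)$-spanning families $(y_i^j)_i$ with $y_0^j=y$ and $\sum_iD(y_i^j,4r_j)\to0$.

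*Non-split points.* Fix $\rho$. For integers $k\ge l$, let $Z_{l,k}$ be the set of admissible $y$ such that:

- $D(y,4r)<1/l$ for all $r<1/k$;
- for $r<1/l$, no $(\rho,r)$-spanning family starting at $y$ has $D(y_i,4r)<1/l$ for all $i$.

These sets cover the non-split points, because $D(y,r)\to0$ by (2.3). The set $Z_{l,k}$ contains no $(\rho,r)$-spanning family with $r<1/k$. So its dimension is at most $m-2+\log C_0/\log(1/\rho)$. Letting $\rho\to0$, the non-split points have dimension at most $m-2$.

*Decay.* At split points, $2\Theta(y)\in\mathbb Z$ by (3.2). The split points are thus a countable union of sets to which Lemma 4.1 applies. In each of them, the points that are exceptional for infinitely many $t=2^{-j}$ have dimension at most $m-2+\delta$.

Since $\delta$ is arbitrary, there is a set $Z$ of dimension at most $m-2$ outside which every admissible $y$ is split and satisfies $D(y,r)=O(r^{2\alpha})$ for some $\alpha>0$. At such a point, (2.1) and the Cauchy–Schwarz inequality give

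$$\Big|r\partial_r\int f\,d\mu_{y,r}\Big|\le Cr^\alpha\|f\|_{C^1}\qquad(f\in C_c^1(B_1)).$$

So $\mu_{y,r}$ converges, at the stated rate, to a dilation-invariant measure. By compactness, and because an integral varifold is determined by its weight, $V_{y,r}$ converges to an integral cone $\mathbf C_y$.

*The cone is a book.* Let $v=(y'-y)/r$ with $|v|\le2$, and let $f\in C_c^1(B_2)$. We have $\int\partial_vf\,d\mu_{y,r}=\delta V_{y,r}(fv)+\int v^\perp\cdot\nabla f\,d\mu_{y,r}$. Writing $v=x-(x-v)$ gives

$$\Big|\int\partial_vf\,d\mu_{y,r}\Big|\le C\|f\|_{C^1}\big(D(y,4r)+D(y',4r)\big)^{1/2},\tag{4.2}$$

provided the last sum is at most $1$.

Since $y$ is split, $\|\mathbf C_y\|$ is therefore invariant under an $(m-1)$-dimensional subspace $L_y$. Thus $\|\mathbf C_y\|=\int\mathcal H^m\llcorner(L_y+\mathbb R_+v)\,d\pi(v)$ for a finite measure $\pi$ on the unit sphere of $L_y^\perp$. The density on the open half-plane in direction $v$ is $\pi(\{v\})$. By integrality this is a positive integer for $\pi$-almost every $v$. So $\mathbf C_y$ is a book.

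*Part 3.* Suppose $\mathbf C_y$ is not a multiple of a plane. Then the seminorm

$$|v|_y=\sup\Big\{\int\partial_vf\,d\|\mathbf C_y\|:f\in C_c^2(B_1),\ \|f\|_{C^2}\le1\Big\}$$

has kernel $L_y$, so $\operatorname{dist}(v,L_y)\le C|v|_y$. Divide these points into countably many sets on which all constants, exponents and threshold radii above are uniform.

Let $y,y'$ lie in one such set, with $r=|y-y'|$ small, and put $v=(y'-y)/r$. By (4.2) and part 2, $|v|_y\le Cr^\alpha$. Integrating (4.2) along the translation by $v$ also gives

$$\Big|\int f\,d\|\mathbf C_y\|-\int f\,d\|\mathbf C_{y'}\|\Big|\le Cr^\alpha\|f\|_{C^1}\qquad(f\in C_c^1(B_1)).$$

Hence $\operatorname{dist}(y'-y,L_y)\le Cr^{1+\alpha}$ and $\operatorname{dist}(L_y,L_{y'})\le Cr^\alpha$. By Whitney's extension theorem, the set is locally contained in a $C^{1,\alpha}$ graph of dimension $m-1$. ∎

*Proof of Theorem A.* Outside a set of dimension at most $m-2$, we have $\int_{B_r(y)}|H|^2d\mu=O(r^{m-2+2\beta})$ for some $\beta>0$. At such a point,

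$$R(y,r)\le\|\delta V_{y,r}\|(B_1)\le Cr^\beta M(y,r)^{1/2}.$$

Integrating (2.2) gives $\sup_{[r,r_0]}M\le C+C\sup_{[r,r_0]}M^{1/2}$, with $C$ independent of $r$. So $M$ is bounded and $y$ is admissible. Apply Theorem 4.2. ∎

## 5. Free boundary: reduction to flat points

Assume the hypotheses of Theorem B. Regard $V$ as a varifold in $\mathbb R^n$, and put $H=H_0+\tilde H$. Let $d$ be the signed distance from $\partial\Omega$, positive inside.

**The measures $\sigma$ and $\mu$ are mutually singular.** Let $\Sigma$ be one of the $C^2$ submanifolds given by second order rectifiability. The first and second derivatives of $d|_\Sigma$ vanish almost everywhere on $\{d=0\}$. At such points the mean curvature of $\Sigma$ has $N$-component $-\operatorname{div}_\Sigma N$, which equals $H\cdot N$ $\mu$-almost everywhere. But this mean curvature is $H-N\,d\sigma/d\mu$. Hence $d\sigma/d\mu=0$. It also follows that $H=H^\perp$ almost everywhere.

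Let $\sigma_{y,r}$ and $H_{y,r}$ be the boundary measure and mean curvature of $V_{y,r}$. Set

$$\theta(y,r)=\sigma_{y,r}(B_1)=r^{1-m}\sigma(B_r(y)).$$

Differentiating $(1+|H|^2)\mu$ with respect to $\sigma$ gives, for $\sigma$-almost every $y$,

$$r^2M(y,r)+\int_{B_1}|H_{y,r}|^2d\mu_{y,r}=o\big(r\theta(y,r)\big).\tag{5.1}$$

When rescaling at $y\in\partial\Omega$, we choose coordinates with $N(y)=-e_n$. On bounded parts of the rescaled boundary,

$$|x_n|+|N+e_n|\le Cr.\tag{5.2}$$

Let $0\le f\in C_c^1(B_1)$ and let $r$ be small. Testing with $fe_n$, and then using the Sobolev inequality, gives

$$\int f\,d\sigma_{y,r}\le2\int\big(|\nabla f\cdot Pe_n|+f|H_{y,r}|\big)d\mu_{y,r},\tag{5.3}$$

$$\|f\|_{L^{m/(m-1)}(\mu_{y,r})}\le C\int\big(|P\nabla f|+f|H_{y,r}|\big)d\mu_{y,r}.\tag{5.4}$$

**Almost every point is admissible.** Fix $y$ satisfying (5.1), and put $S(r)=M(y,r)+\theta(y,r)$. By (5.1)–(5.3),

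$$R(y,r)\le Cr^{1/2}S(r),\qquad\theta(y,r/2)\le CM(y,r)+Cr^{1/2}S(r).$$

With (2.2), this gives $S(r)\le C\Theta(y,r_0)+Cr_0^{1/2}\sup_{[r,r_0]}S$ for $r\le r_0/4$. Taking $r_0$ small shows that $S$ is bounded. So $y$ is admissible. The bound on $\theta$ also gives $\sigma\ll\mathcal H^{m-1}$.

Moreover, $\Theta(y)>0$ for $\sigma$-almost every $y$. Indeed, (5.4) gives $M(y,r/2)^{1-1/m}\le CS(r)$. If $\Theta(y)=0$, then $M(y,r/2)=o(S(r))$, and so $S(r/4)=o(S(r))$. This forces $\sigma(B_r(y))=O(r^{n+1})$, which holds only on a $\sigma$-null set.

**The reduction.** By Theorem 4.2, at $\sigma$-almost every $y$ the tangent cone is a unique nonzero book $\sum_i|L+\mathbb R_+v_i|$. Passing to the limit in (1.1) gives

$$\sigma_{y,r}\to\vartheta(y)\,\mathcal H^{m-1}\llcorner L,\qquad\sum_iv_i=-\vartheta(y)N(y),$$

for some $\vartheta(y)\ge0$. In view of part 3 of that theorem and $\sigma\ll\mathcal H^{m-1}$, Theorem B follows from the next statement.

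**Proposition 5.1.** *The set of $y$ at which $\mathbf C_y$ is a positive multiple of a plane is $\sigma$-null.*

The rest of the paper proves this by contradiction. A tangent plane $T_y$ at $y\in\partial\Omega$ lies in a half-space, so it is contained in $T_y\partial\Omega$. If the proposition fails, Egorov's theorem gives an integer $Q\ge1$ and a compact set $F\subset\partial\Omega$ of admissible points such that $\sigma(F)>0$ and, uniformly for $y\in F$,

$$\mu_{y,r}\to Q\mathcal H^m\llcorner T_y,\qquad\theta(y,r)\to0,\qquad\text{(5.1) holds}.$$

In particular $r=o(\theta(y,r))$. The two-sided mass bounds also give, for small $s\le r$:

$$\text{an }s\text{-separated subset of }F\cap B_r(x)\text{ has at most }C(r/s)^m\text{ points}.\tag{5.5}$$

From now on $r$ is small, and all constants and $o(\cdot)$ terms are uniform on $F$.

## 6. Height estimates on $F$

For $y\in F$ and an $m$-dimensional subspace $T$, define

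$$h(y,r,T)^2=\int\varphi\operatorname{dist}(x,T)^2d\mu_{y,r},\qquad h(y,r)=\min_{T\subset T_y\partial\Omega}h(y,r,T),$$

$$E(y,r)^2=h(y,r)^2+r\theta(y,r).$$

Then $E(y,r)\to0$, and $E(y,tr)\le C_tE(y,r)$ for $t\le1$.

As in Hardt–Simon [HS], monotonicity controls the change of height between scales. For $s\in[r/2,r]$, identity (2.1) gives $|s\partial_sh(y,s,T)^2|\le Ch(y,s,T)D(y,r)^{1/2}+CD(y,r)$. Hence

$$|h(y,s,T)-h(y,r,T)|\le CD(y,r)^{1/2}\qquad(r/2\le s\le r).\tag{6.1}$$

The same bound follows for the minimum $h(y,\cdot)$.

**Lemma 6.1.** *There is $\alpha\in(0,1]$ with the following property. Let $y\in F$, let $E=E(y,r)$, and let $T$ attain $h(y,r)$. Write $x=(x',x'')\in T\times T^\perp$.*

**(a)** *We have $\theta(y,r/4)\le CE$, $r=o(E)$, and*
$$\int_{B_{1/2}}\big(|x''|^2+|P-P_T|^2\big)d\mu_{y,r}\le CE^2,\qquad \mu_{y,r}(B_{1/4}\cap\{|x''|>\delta\})\le C_\delta E^{\frac{2m}{m-1}}.$$

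**(b)** *We have $\mathbf e(y,r/8)\le CE^2$. For $t\le1$, we have $I(y,tr/8)\le Ct^{1/8}E^2$ and $E(y,tr)\le CE\log(2/t)$.*

**(c)** *For $z\in F\cap B_{r/4}(y)$ and $t\le1/4$,*
$$\operatorname{dist}(z-y,T)\le CrE,\qquad E(z,tr)+h(z,tr,T)\le CE\log(1/t).$$

**(d)** *For such $z$ and $t$, we have $|h(z,tr)-h(z,tr/2)|\le CE$. The set $Z_t$ of those $z$ for which this difference exceeds $Ct^\alpha E$ is covered by $Ct^{3/2-m}$ balls of radius $tr$.*

*Proof.* (a) Test with $\zeta^2x''$, where $\zeta$ is a cutoff equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. Use $\operatorname{div}_Vx''=\frac12|P-P_T|^2$ and $|Px''|\le|P-P_T||x''|$. By (5.1) and (5.2), the first variation is at most $CE^2$ in absolute value. This gives the integral bound.

Now (5.3) and $|Pe_n|\le|P-P_T|$ give $\theta(y,r/4)\le CE$, and hence $r=o(E)$. The last estimate follows from (5.4) applied to $|x''|^2$ times a cutoff. We record that

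$$r\,\sigma_{y,r}(B_{1/4})+\int_{B_{1/4}}|H_{y,r}|^2d\mu_{y,r}\le CrE=o(E^2).\tag{6.2}$$

(b) Apply Proposition 3.1 at radius $r/8$, with $e_1,\dots,e_{m-1}\in T$. By (a), (5.2), (6.2) and $H=H^\perp$, we have $\mathcal E\le CE^2$. The same facts bound $R$. We obtain

$$|\Theta(y,r/8)-Q|\le CE^2,\qquad R(y,r/8)\le Cr^{1/2}E^{3/2}.$$

Let $A=\sup_{t\le1}t^{1/4}E(y,tr)$. It is finite, and $r=o(A)$. The bound on $R$, used at all smaller radii, gives

$$I(y,tr/8)\le Ct^{1/8}r^{1/2}A^{3/2}=t^{1/8}o(A^2).$$

Thus $\mathbf e(y,r/8)\le CE^2+o(A^2)$. By (2.3) and (6.1), $h(y,tr)\le(CE+o(A))\log(2/t)$. For $t\le1/4$ we also have $tr\,\theta(y,tr)\le Ctr\,E(y,4tr)\le CrA=o(A^2)$. Hence $A\le CE+o(A)$. So $A\le CE$, and (b) follows.

(c) Put $\delta=\operatorname{dist}(z-y,T)/r$. Some $m$-plane in $T_z\partial\Omega$ lies within $Cr$ of $T$. Therefore $E(z,r/4)+h(z,r/4,T)\le C(E+\delta)$. By (b) at $z$, (2.3) and (6.1),

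$$E(z,tr)+h(z,tr,T)\le C(E+\delta)\log(1/t).$$

On the other hand, the triangle inequality and $\Theta(z,tr)\ge1/2$ give $h(z,tr,T)\ge\delta/(2t)-C_tE$. A fixed small $t$ yields $\delta\le CE$.

(d) For $t\ge1/128$, use (c). For smaller $t$, the difference is at most $C\mathbf e(z,4tr)^{1/2}\le CE$. By (b) and (c), Lemma 4.1 applies at radius $r/32$ to boundedly many sets covering $F\cap B_{r/4}(y)$, with $\beta=1/8$, $\delta=1/2$ and $\eta=CE^2$. ∎

## 7. A lemma on subharmonic functions

For a subharmonic function $w\ge0$ on a ball in $\mathbb R^m$, set

$$\omega(y,s)^2=s^{-m-2}\int\varphi(|x-y|^2/s^2)\,w^2dx.$$

Let $w_{y,s}$ denote the mean of $w$ over $B_s(y)$. We use the standard estimates

$$\sup_{B_s(y)}w\le Cw_{y,2s},\qquad \sup_{B_{s/2}(y)}w\le Cs\,\omega(y,s),\qquad\Delta w(B_{s/4}(y))\le Cs^{m-1}\omega(y,s),$$

and the following consequence of Jensen's formula:

$$w_{y,s}-w_{y,\rho}\le Cs\rho^{1-m}\,\Delta w(B_s(y))\qquad(\rho<s).\tag{7.1}$$

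At a Lebesgue density point of $\{w=0\}$, the first estimate shows that $w$ vanishes to infinite order, so $\Delta w(B_s)=o(s^m)$ there. Consequently,

$$\Delta w\llcorner\{w=0\}\ \text{ is singular with respect to }\mathcal L^m.\tag{7.2}$$

Let $\mathcal C_\Lambda$ be the class of pairs $(w,K)$ defined as follows. The function $w$ is subharmonic on $B_{1/5}$ with $0\le w\le\Lambda$, and $K\subset\bar B_{1/16}$ is compact. For all $y\in K$, $r\le1/16$ and $t\le1/4$, with $A=\omega(y,r)+r$, we require:

- **(i)** $\omega(y,r)\le\Lambda r^\alpha$;
- **(ii)** $|\omega(z,tr)-\omega(z,tr/2)|\le\Lambda A$ for all $z\in K\cap B_{r/4}(y)$;
- **(iii)** among the $z\in K\cap B_{r/4}(y)$ for which this difference exceeds $\Lambda At^\alpha$, at most $\Lambda t^{3/2-m}$ can have mutual distances greater than $tr$.

**Lemma 7.1.** *For $(w,K)\in\mathcal C_\Lambda$, $y\in K$ and $s\le1/16$,*

$$\omega(y,s)\le Cs^{1-m}\Delta w(B_{2s}(y))+Cs.\tag{7.3}$$

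*Moreover, $\Delta w(\{\operatorname{dist}(\cdot,K)\le s\})\to0$ as $s\to0$, uniformly on $\mathcal C_\Lambda$.*

*Proof.* Summing (ii) over dyadic scales gives

$$\omega(z,tr)\le CA\log(1/t)\qquad(z\in K\cap B_{r/4}(y),\ t\le1/4).\tag{7.4}$$

By (7.1) and (7.4),

$$\omega(y,s)\le Cs^{-1}w_{y,2s}\le C_ts^{1-m}\Delta w(B_{2s}(y))+Ct\log(1/t)\,(\omega(y,s)+s).$$

A fixed small $t$ gives (7.3).

The class $\mathcal C_\Lambda$ is compact under $L^2_{\rm loc}$ convergence of $w$ and Hausdorff convergence of $K$. So it suffices to show that $\Delta w(K)=0$ for each pair. Suppose $\Delta w(K)>0$.

*Step 1: blow-up.* By (i), $w=0$ on $K$. By (7.2) and differentiation of measures, some $y\in K$ satisfies

$$r^{-m}\Delta w(B_r(y))\to\infty,\qquad \Delta w(B_r(y)\setminus K)=o\big(\Delta w(B_r(y))\big).$$

Thus $\omega(y,r)/r\to\infty$, and there are $r_i\to0$ with $\omega(y,r_i/8)\ge\omega(y,r_i)/8$. Put

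$$w_i(x)=\frac{w(y+r_ix)}{r_i\,\omega(y,r_i)},\qquad K_i=\frac{K-y}{r_i}\cap B_{1/4}.$$

A subsequence converges in $L^2_{\rm loc}(B_1)$ to a subharmonic $v\ge0$ that is not identically zero in $B_{1/8}$. Also $\Delta w_i(B_{1/4}\setminus K_i)\to0$. Write $\omega_i,\omega_v$ for the functions $\omega$ associated with $w_i,v$.

By (7.4), for $z\in K_i$ and small $t$,

$$\omega_i(z,t)\le C\log(1/t),\qquad \Delta w_i(B_t(z))\le Ct^{m-1}\log(1/t).$$

By (i), $\omega_i(z,0+)=0$. Summing over dyadic scales, $\omega_i(z,t)\le Ct^\alpha$ unless $z$ is exceptional in (iii) at one of the scales $2^{-j}t$, $j\ge0$. These exceptional points have $\Delta w_i$-measure at most $Ct^{1/2}\log(1/t)$. Passing to the limit,

$$\Delta v\big(\{z\in B_{1/4}:\omega_v(z,t)>Ct^\alpha\}\big)\le Ct^{1/3}.\tag{7.5}$$

Let $S=\{0\}\cup(B_{1/4}\cap\operatorname{spt}\Delta v)$ and $\varrho=\operatorname{dist}(\cdot,S)$. Every point of $S$ is a limit of points of $K_i$. Hence $v\le C\varrho\log(1/\varrho)$ in $B_{1/8}$. In that ball, $v$ is therefore continuous, vanishes on $S$, and is harmonic off $S$. The gradient estimate for nonnegative harmonic functions gives, off $S$,

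$$|\nabla v|\le Cv/\varrho\le C\log(1/\varrho).\tag{7.6}$$

*Step 2: the gradient is rarely large near $S$.* Fix $a>0$. For small $t$, let

$$U_t=\{x\in B_{1/8}:t/2<\varrho(x)\le t,\ |\nabla v(x)|>a\}.$$

Take $x\in U_t$ and a nearest point $z\in S$. By (7.6), $v(x)\ge cat$, so $v_{z,2t}\ge cat$. With $\rho=t^{1+1/(6m)}$, we have $v_{z,\rho}=o(t)$. Then (7.1) gives

$$\Delta v(B_{3t}(x))\ge ca\,t^{m-1+1/6}.$$

Every $z'\in B_{3t}(x)$ has $\omega_v(z',8t)\ge ca$. By (7.5), the union of these balls has $\Delta v$-measure at most $Ct^{1/3}$. So a $t$-separated subset of $U_t$ has at most $C_at^{7/6-m}$ points, and $|U_t|\le C_at^{7/6}$.

By (7.6), $\varrho\le C\epsilon/a$ on $\{0<v<\epsilon,\ |\nabla v|>a\}$. Summing over dyadic $t$ gives

$$\frac1\epsilon\int_{B_{1/8}\cap\{0<v<\epsilon,\ |\nabla v|>a\}}|\nabla v|^3\longrightarrow0\qquad(\epsilon\to0).\tag{7.7}$$

*Step 3: $v$ is harmonic.* Nonnegative subharmonic functions belong to $W^{1,2}_{\rm loc}$. For a unit vector $e$, put $f=(\partial_ev-a)_+$. In $B_{1/8}$, this function is subharmonic on $\{v>0\}$ and vanishes almost everywhere on $\{v=0\}$.

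For $0<\delta<\epsilon$, define $\chi$ by $\chi(0)=0$ and the following continuous derivative. The function $\chi'$ vanishes outside $[\delta,2\epsilon]$, equals $1/\epsilon$ at $2\delta$, and is affine on $[\delta,2\delta]$ and on $[2\delta,2\epsilon]$. For $0\le\phi\in C_c^\infty(B_{1/8})$,

$$0\le\int f\,\Delta(\phi\chi(v))\le\int f\chi(v)\Delta\phi+\frac C\epsilon\int_{\{v<2\epsilon\}}f|\nabla v|+\frac C{\epsilon\delta}\int_{\{v<2\delta\}}f|\nabla v|^2,$$

with all integrals over $B_{1/8}$. Let $\delta\to0$ and then $\epsilon\to0$. By (7.7), $\int f\Delta\phi\ge0$.

Letting $a\to0$, we see that $(\partial_ev)_+$ is subharmonic for every $e$. Hence $v\in W^{2,2}_{\rm loc}(B_{1/8})$. Its Hessian vanishes almost everywhere on $\{v=0\}$, so $v$ is harmonic in $B_{1/8}$. Since $v\ge0$ and $v(0)=0$, it vanishes identically there. This is a contradiction. ∎

## 8. Almost quadratic decay at $\sigma$-almost every point of $F$

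**Lemma 8.1.** *Let $y_j\in F$, $r_j\to0$ and $E_j=E(y_j,r_j)$. Rotate so that $N(y_j)=-e_n$ and the optimal planes all equal $T=\mathbb R^m$. After passing to a subsequence, there is a subharmonic $w$ on $B_{1/5}^m$, with $0\le w\le C$, that has the following property.*

*If $z_j\in F$, $(z_j-y_j)/r_j\to\xi\in\bar B_{1/16}$ and $s\le1/16$, then all limit points of $h(z_j,sr_j)/E_j$ and of $E(z_j,sr_j)/E_j$ lie in $[\omega(\xi,s),\,\omega(\xi,s)+Cs]$.*

*Proof.* Write $V_j,\mu_j$ for the rescalings. Suppose $X$ is supported in $B_{1/4}$, with $|X|\le C$ and $|X\cdot e_n|\le C|x_n|$. By (5.2) and (6.2),

$$|\delta V_j(X)|\le o(E_j)\|X\|_{L^2(\mu_j)}+o(E_j^2).\tag{8.1}$$

We use test functions $\phi(x)=\phi_0(x')\chi(|x''|)\ge0$ supported in $B_{1/4}$, with $\chi=1$ near $0$. They satisfy $|\partial_n\phi|\le C|x_n|$.

*The harmonic part.* By Lemma 6.1(a), a subsequence satisfies $E_j^{-1}x''\mu_j\to Q\bar u\,\mathcal H^m\llcorner T$ in $B_{1/4}$, with $\|\bar u\|_{L^2}\le C$. Put $g=\bar u-(\bar u\cdot e_n)e_n$.

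For $e$ orthogonal to $T$ and to $e_n$, the field $X=\phi e-(x\cdot e)\nabla\phi$ has $\operatorname{div}_VX=-(x\cdot e)\,P:D^2\phi$. Apply (8.1), divide by $E_j$ and pass to the limit. This shows that $g$ is harmonic.

*The subharmonic part.* Let $v=x''-E_jg(x')$ and $f=|v|^2$. Along a subsequence, $E_j^{-2}f\mu_j$ converges to a measure $\mathfrak m$ in $B_{1/4}$. By Lemma 6.1(a), the mass of $\{|x''|>\delta\}$ in $B_{1/4}$ is $o(E_j^2)$. So $\mathfrak m$ is supported on $T$. Splitting at $|x''|=\delta$ and using the Cauchy–Schwarz inequality also gives

$$\int_{\operatorname{spt}\phi}f\,|P-P_T|\,d\mu_j=o(E_j^2).$$

For a constant vector $a\in T$, take $X=\frac12\phi\nabla f-\frac12f\nabla\phi-\phi fa$. Then $|X|\le C|v|$, and $\delta V_j(X)=o(E_j^2)$ by (8.1). Since $g$ is harmonic,

$$\tfrac12P:D^2f\ge|Dv\,P|^2-CE_j|v||P-P_T|.$$

Also $|Dv\,P|^2-a\cdot P\nabla f\ge-|a|^2f$. Dividing by $E_j^2$ and passing to the limit gives

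$$\tfrac12\Delta\mathfrak m-a\cdot\nabla\mathfrak m+|a|^2\mathfrak m\ge0\qquad\text{for every }a\in T.$$

Taking $a=0$ shows that $\mathfrak m$ is a subharmonic function. The inequality persists for $\tilde{\mathfrak m}$, a mollification of $\mathfrak m$ plus a positive constant. Optimizing in $a$ pointwise gives $2\tilde{\mathfrak m}\Delta\tilde{\mathfrak m}\ge|\nabla\tilde{\mathfrak m}|^2$, that is, $\Delta\sqrt{\tilde{\mathfrak m}}\ge0$. Hence $w=\sqrt{\mathfrak m}$ is subharmonic, and $w\le C$ on $B_{1/5}$.

Suppose $\ell_j\to\ell$ are affine maps $T\to T^\perp$ with $\ell\cdot e_n=0$. Then $(\bar u-g)\cdot(g-\ell)=0$, so

$$E_j^{-2}|x''-E_j\ell_j(x')|^2\mu_j\to(w^2+Q|g-\ell|^2)\,\mathcal H^m\llcorner T.\tag{8.2}$$

*The heights at $z_j$.* Put $\xi_j=(z_j-y_j)/r_j$. By Lemma 6.1(c), $\xi\in T$ and, along a subsequence, $\xi_j''/E_j\to p$. By (5.2), $p\cdot e_n=0$. Now (8.2) with $\ell=p$, together with $h(z_j,sr_j,T)\le CE_j\log(1/s)$ for all small $s$, forces $p=g(\xi)$.

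For the upper bound, choose a plane in $T_{z_j}\partial\Omega$ within $Cr_j=o(E_j)$ of the graph of $E_jDg(\xi)$. Apply (8.2) with $\ell$ the first-order Taylor polynomial of $g$ at $\xi$.

For the lower bound, translate the optimal plane for $h(z_j,sr_j)$ to pass through $\xi_j$. Both this plane and $T$ have $L^2(\mu_j)$ height $O(E_j)$ in $B_{s/2}(\xi_j)$, and $\mu_j\to Q\mathcal H^m\llcorner T$. So the plane is the graph of $E_j\ell_j$ with $\ell_j$ bounded. By (5.2), $\ell_j\cdot e_n\to0$, and (8.2) applies.

Finally, $sr_j\theta(z_j,sr_j)=o(E_j^2)$ by (6.2), so $E$ and $h$ have the same limits. ∎

**Lemma 8.2.** *For $\kappa\in(0,1)$ there is $q\in(0,1/8]$ such that*

$$\Phi(y,r)=r^{m-1}E(y,r)\big(E(y,r)/r^{1-\kappa}\big)^q$$

*has the following property. For small $r$ and $y\in F$, the set $F\cap\bar B_{r/16}(y)$ is covered by countably many balls $\bar B_{t_ir/16}(y_i)$, centred in that set and with $t_i\le1/4$, such that*

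$$\sum_i\Phi(y_i,t_ir)\le\tfrac12\Phi(y,r),\qquad\sum_it_i^{m-5/4}\le C_\kappa.$$

*Proof.* Write $E=E(y,r)$. Then

$$\frac{\Phi(y_i,t_ir)}{\Phi(y,r)}=t_i^{m-1-q+\kappa q}\Big(\frac{E(y_i,t_ir)}E\Big)^{1+q}.\tag{8.3}$$

For each dyadic $t\le t_0$, cover $Z_t\cap\bar B_{r/16}(y)$ by $Ct^{3/2-m}$ balls of radius $tr/16$, using Lemma 6.1(d). By Lemma 6.1(c), their total contribution to (8.3) is at most $C\sum_{t\le t_0}t^{3/8}\log^2(1/t)$. Fix $t_0$, independently of $q$, so that this is at most $1/4$.

Let $F'$ be the rest of $F\cap\bar B_{r/16}(y)$. Since $h(z,0+)=0$, summing over dyadic scales gives

$$h(z,tr)\le CEt^\alpha\qquad(z\in F',\ t\le1/4).\tag{8.4}$$

Cover $F'$ using a maximal $\tau r/16$-separated subset, all with $t_i=\tau\le1/128$. The bound on $\sum t_i^{m-5/4}$ is then clear. It remains to choose $\tau$ and $q$ so that these balls contribute at most $1/4$ to (8.3) for all small $r$.

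Suppose this fails, for given $\tau$ and $q$, along a sequence $r_j\to0$. Take $w$ from Lemma 8.1, and let $K$ be a Hausdorff limit of the closures of the rescaled sets $F'$. By (8.4) and Lemmas 6.1(d) and 8.1, $(w,K)\in\mathcal C_\Lambda$, with $\Lambda$ independent of $\tau$ and $q$.

The centres subconverge to at most $C\tau^{-m}$ points $\xi_i\in K$, which are $\tau/16$-separated. By (i), the numbers $b_i=\tau^{1-m}\Delta w(B_{2\tau}(\xi_i))$ are bounded by $C$. Hence Lemma 8.1 and (7.3) give

$$\frac14\le C\tau^{m-1-q+\kappa q}\sum_i(b_i+\tau^{1+q})\le C_2\tau^{-q}\epsilon(\tau)+C_2\tau^{\kappa q}.$$

Here $\epsilon(\tau)=\sup_{\mathcal C_\Lambda}\Delta w(\{\operatorname{dist}(\cdot,K)\le2\tau\})$, and $C_2$ is independent of $\tau$ and $q$.

Choose $A>1$ with $C_2A^{-\kappa}\le1/10$. By Lemma 7.1, choose $\tau$ with $C_2A\epsilon(\tau)\le1/10$ and $\tau^{-1/8}\ge A$. Define $q$ by $\tau^{-q}=A$. For these choices the displayed inequality is false, which proves the lemma. ∎

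**Corollary 8.3.** *For $\sigma$-almost every $z\in F$ and every $\kappa\in(0,1)$, we have $E(z,s)\le s^{1-\kappa}$ for all small $s$.*

*Proof.* Fix $\kappa$. Start from a finite cover of $F$ by small balls and iterate Lemma 8.2. This gives a family of balls, arranged in generations, over which $\sum\Phi<\infty$.

For a child $(y_i,t_ir)$ of $(y,r)$, put $a_i=CE(y,r)\log(1/t_i)$. By Lemma 6.1(c), $E(z,s)\le a_i$ for all $z\in F\cap B_{r/4}(y)$ and $s\in[t_ir/4,r/4]$.

Call the child *bad* if $a_i>(t_ir/4)^{1-\kappa}$. For a bad child, Lemma 6.1(a) gives

$$\sigma(\bar B_{t_ir/16}(y_i))\le C(t_ir)^{m-1}a_i\Big(\frac{a_i}{(t_ir)^{1-\kappa}}\Big)^q\le Ct_i^{m-5/4}\Phi(y,r).$$

So the measures of the bad balls are summable. By the Borel–Cantelli lemma, almost every $z$ lies in only finitely many of them. Following a chain of successive children containing $z$ gives the claim for this $\kappa$. Now take a sequence $\kappa\to0$. ∎

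## 9. End of the proof of Theorem B

By Egorov's theorem we shrink $F$, keeping $\sigma(F)>0$, so that Corollary 8.3 holds uniformly on $F$ for each $\kappa$. Then $E(y,r)^2=o(r)$. Set

$$b_k(y)=\log_2\big(2^{mk}\sigma(B_{2^{-k}}(y))\big).$$

Uniformly on $F$, for large $k$,

$$0\le b_k=o(k),\qquad b_{k+1}\le b_k+m.\tag{9.1}$$

*Step 1: a mean value estimate.* For $y\in F$, put $G(r)=r\int\varphi\,x_n\,d\mu_{y,r}$. Let $X=\Psi e_n+\varphi\,x_nx$, where $\Psi(x)=\frac12\int_{|x|^2}^\infty\varphi(t)\,dt$. Then $\operatorname{div}_VX=x_n(m\varphi+2\varphi'|Px|^2)$, and (2.1) gives

$$G'(r)=-\delta V_{y,r}(X)-2\int x_n\varphi'|x^\perp|^2d\mu_{y,r}\le C\theta(y,r).$$

Here we used (5.1) and $W(y,r)\le CE(y,2r)^2\le r\le\theta(y,r)$. Since $G(0+)=0$ and $|d(y+rx)-rx_n|\le Cr^2$ on $B_1$, we obtain

$$r^{-m}\int_{B_{r/2}(y)}d\;d\mu\le C\int_0^r\theta(y,s)\,ds.\tag{9.2}$$

*Step 2: choice of scales.* We claim that for every integer $J\ge1$ there are arbitrarily small $r$, and sets $F'\subset F$ with $\sigma(F')\ge\sigma(F)/2$, such that for all $y\in F'$

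$$\theta(y,s)\le C\theta(y,r)\quad(s\le r),\qquad\sigma(B_{2^{-J}r}(y))\le C2^{-mJ}\sigma(B_r(y)).\tag{9.3}$$

The constant $C$ does not depend on $J$.

Let $\mathbb E$ denote the $\sigma$-average over $F$. Put $r=2^{-k}$ and $s=2^{-J}r$, and let $\{y_i\}$ be a maximal $s/2$-separated subset of $F$. By (5.5),

$$\int_F\frac{\sigma(B_r(y))}{\sigma(B_s(y))}\,d\sigma(y)\le\sum_i\sigma(B_{2r}(y_i))\le C2^{mJ}.$$

Thus $\mathbb E\,2^{b_k-b_{k+J}}\le C$, and so $\mathbb E(b_k-b_{k+J})_+\le C$. By (9.1), the telescoping sum $\sum_{k=l}^{3l}(b_{k+J}-b_k)$ is $o(l)$ for fixed $J$. Therefore

$$\sum_{k=l}^{3l}\mathbb E|b_{k+J}-b_k|\le C_3l\qquad(l\ge l(J)),\tag{9.4}$$

with $C_3$ independent of $J$.

Fix an integer $J_0\ge4C_3$. For $y\in F$, discard those $k\in[l,2l)$ for which $b_{k+iJ_0}-b_k>iJ_0$ for some $i\ge1$. For large $l$, (9.1) forces $iJ_0\le l$.

In each residue class modulo $J_0$, cover the discarded indices from left to right by disjoint blocks $k,k+J_0,\dots,k+(i-1)J_0$ of this kind. This shows that their number is at most $J_0^{-1}\sum_{k=l}^{3l}|b_{k+J_0}-b_k|$. Its average is at most $l/4$.

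Also discard the $k$ with $b_{k+J}-b_k>4C_3$. By (9.4), their average number is at most $l/4$.

So some $k\in[l,2l)$ is retained on a set $F'$ of at least half the measure of $F$. On $F'$ we have $b_{k+J}\le b_k+4C_3$, and $b_{k+j}\le b_k+j+mJ_0$ for all $j\ge0$. This is (9.3) with $r=2^{-k}$.

*Step 3: the last blow-up.* Cover $F'$ by balls of radius $r$ with $r$-separated centres in $F'$. Their eightfold enlargements have bounded overlap. So some centre $y_0$ satisfies

$$\sigma(F'\cap B_r(y_0))\ge c\,\sigma(B_{8r}(y_0)),$$

with $c>0$ independent of $J$. Put $a=\theta(y_0,8r)$, so that $r=o(a)$. Define

$$F_J=\frac{F'-y_0}r\cap B_1,\qquad\gamma_J=\frac{d(y_0+rx)}{ar}\,\mu_{y_0,r},\qquad\lambda_J=\frac1a\,\sigma_{y_0,r}.$$

By (9.2) and (9.3),

$$\gamma_J(B_s(\xi))\le Cs^{m+1}\qquad(\xi\in F_J,\ s\le3).\tag{9.5}$$

Let $J\to\infty$, with $r\to0$. Rotate so that $N(y_0)=-e_n$ and the optimal plane at radius $12r$ is a fixed $T$. Along a subsequence, in $B_3$,

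$$\gamma_J\to\gamma,\qquad\lambda_J\to\lambda,\qquad\lambda_J\llcorner F_J\to\lambda',\qquad 0\ne\lambda'\le\lambda.$$

By Lemma 6.1(a), $\int_{B_3}(|x''|^2+|P-P_T|^2)\,d\mu_{y_0,r}=o(r)=o(a)$. So $\gamma$ is supported on $T$. By (5.1), $\int_{B_3}|H_{y_0,r}|\,d\mu_{y_0,r}=o(a)$.

For $\phi\in C_c^\infty(B_3)$, test the first variation with $\phi e_n-x_n\nabla\phi$ and divide by $a$. In the limit,

$$\int P_T:D^2\phi\,d\gamma=\int\phi\,d\lambda.$$

Thus $\gamma$ is a nonnegative subharmonic function on $T\cap B_3$, with $\Delta\gamma=\lambda\ge\lambda'$. By (9.5), it vanishes on $\operatorname{spt}\lambda'$. By (7.2), $\lambda'$ is singular with respect to $\mathcal L^m$.

On the other hand, (5.5) and the second inequality in (9.3) give $\lambda_J(F_J\cap B_s(\xi))\le Cs^m$ for all $\xi$ and all $s\in[2^{-J},1]$. Hence $\lambda'\le C\mathcal L^m$. So $\lambda'=0$, a contradiction.

This proves Proposition 5.1, and with it Theorem B. ∎
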